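\documentclass[12pt]{amsart}
\usepackage{amsthm,amsmath,amssymb}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\oM}{\overline{\mathcal{M}}}
\newcommand{\oH}{\overline{\mathcal{H}}}
\newcommand{\Eff}{\overline{\operatorname{Eff}}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\eps}{\varepsilon}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}
\title[Pointed hyperelliptic loci]{Pointed hyperelliptic loci, and the pseudoeffective cones of moduli spaces of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
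We study the loci in $\oM_{g,n}$ of hyperelliptic curves with any number of marked Weierstrass points, conjugate pairs, and free points. We prove that for every $g\ge 2$ each of them is rigid and spans an extremal ray of the pseudoeffective cone. In fact, each locus has negative degree against a class that is non-negative on all other subvarieties of the same dimension. This extends the genus two theorems of Chen--Tarasca and Blankers to all genera, and from the effective cone to its closure.
\end{abstract}
\maketitle

\section*{Introduction}
The usual way to show that a divisor on $\oM_{g,n}$ is extremal is to cover it by curves that meet it negatively. Such a curve is non-negative on every other prime divisor. The divisor is then rigid, and it is extremal in the pseudoeffective cone, the closure of the effective cone. In higher codimension test classes of this kind are hard to find. Most extremality results are proved instead by pushing an effective decomposition forward along morphisms and examining its components one by one. That method concerns actual cycles, and does not by itself control their limits.

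The first examples away from the boundary were hyperelliptic. Chen and Coskun \cite{CC} proved extremality in the effective cone for the hyperelliptic locus in $\oM_4$, and for the locus of hyperelliptic curves with a marked Weierstrass point in $\oM_{3,1}$. Chen and Tarasca \cite{CT} treated genus two curves with any number of marked Weierstrass points, and Blankers \cite{Bla} added conjugate pairs and free points, again in genus two. Mullane \cite{Mul} obtained further extremal cycles from strata of differentials.

The extension to higher genus is raised in \cite{CT} and \cite[Sec.~3]{Bla}, and for curves without markings in \cite[Question 4.2]{Che}. The case of two Weierstrass points plays a special role. Working in the cone of effective tautological classes, Chen and Tarasca \cite[Thm.~4]{CT} reduce any larger number of Weierstrass points to this case, in every genus. They settle it in genus two by means of an explicit formula for the class. The difficulty is that the forgetful maps do not distinguish two different Weierstrass points from two points on a rational tail attached at a single one.

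We solve the problem for all genera and all markings, in the pseudoeffective cone. No formula for the classes of the loci is needed.

Several ideas in the proof come from earlier work. The reduction to a few base cases by forgetful maps follows \cite{CT} and \cite{Bla}; we adapt it to limits of cycles. The infinitesimal invariant of the Ceresa cycle was computed by Collino and Pirola \cite{CP}, and Pirola and Zucconi \cite{PZ} applied it to families of dimension at least $2g-1$ by looking for deformations that kill a pencil of differentials. The pointwise meaning of the class $\lambda_g$ was used by Keel and Sadun \cite{KS} to study complete subvarieties of $\mathcal A_g$.

\section{Statement of results}
Fix $g\ge2$ and integers $0\le\ell\le 2g+2$ and $m,r\ge0$, and set $n=\ell+2m+r$. Let
$$
\oH_{g,\ell,2m,r}\subset\oM_{g,n}
$$
be the closure of the locus of smooth hyperelliptic curves on which the first $\ell$ markings are Weierstrass points, the next $2m$ form $m$ conjugate pairs, and the last $r$ are arbitrary. It is irreducible of dimension $2g-1+m+r$. When there are no markings we write $\oH_g$.

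Call a $k$-dimensional subvariety $X$ of a projective variety {\em negative} if some linear form $\gamma$ on numerical classes of $k$-cycles satisfies $\gamma(X)<0$, and $\gamma(Z)\ge0$ for every other $k$-dimensional subvariety $Z$. Our main result is the following.

\begin{thm}\label{thm:main}
For all $g\ge 2$ and all $\ell,m,r$ as above, $X=\oH_{g,\ell,2m,r}$ is a negative subvariety of $\oM_{g,n}$. In particular:
\begin{enumerate}
\item $[X]$ spans an extremal ray of the pseudoeffective cone;
\item an effective cycle numerically equivalent to a multiple of $X$ is equal to that multiple of $X$.
\end{enumerate}
\end{thm}

\begin{rem}
Rigidity and extremality modulo rational equivalence, as considered in \cite{Bla}, follow from (2). The loci in the theorem include the hyperelliptic components of the strata of holomorphic differentials, and the closure $\oH_{g,2,0,0}$ of the double ramification locus of type $(2,-2)$.
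\end{rem}

There are two main steps. The first controls limits of cycles in $\oM_g$, and requires a constant that does not depend on the cycle. Let
$$
M=(8g+4)\lambda_1-g\delta_0-\sum_{i=1}^{\lfloor g/2\rfloor}4i(g-i)\delta_i
$$
be the divisor class of Moriwaki \cite{Mor}.

\begin{thm}\label{thm:gap}
Let $g\ge3$, and let $A$ be an ample class on $\oM_g$. There is a constant $c>0$ such that
\begin{equation}\label{eq:gap}
\lambda_g M A^{g-2}\cdot Z\ \ge\ c\,\lambda_gA^{g-1}\cdot Z
\end{equation}
for every subvariety $Z\subset\oM_g$ of dimension $2g-1$ that contains a smooth non-hyperelliptic curve.
\end{thm}

The second step separates two distinct Weierstrass points from two coinciding ones. Write $W=\oH_{g,1,0,0}$, and let $\sigma:\oM_{g,1}\to\oM_{g,2}$ attach a rational tail carrying both markings.

\begin{thm}\label{thm:two}
For $g\ge2$ the class $[\oH_{g,2,0,0}]-(2g+1)[\sigma(W)]$ is not pseudoeffective.
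\end{thm}

\begin{rem}
This class is killed by both forgetful maps to $\oM_{g,1}$. Its analogue in genus one is a positive multiple of $\delta_0$, so Theorems \ref{thm:main} and \ref{thm:two} both fail for $g=1$.
\end{rem}

Section \ref{sec:notation} collects the results that we quote. Section \ref{sec:negative} gives the formal properties of negative subvarieties, and Section \ref{sec:numbers} computes some intersection numbers on $\oH_g$. Theorem \ref{thm:gap} is proved in Section \ref{sec:ceresa}. Section \ref{sec:one} treats one Weierstrass point and one conjugate pair. In Section \ref{sec:two} we prove Theorem \ref{thm:two}, and then Theorem \ref{thm:main}.

\section{Notation and known results}\label{sec:notation}
We work over $\CC$. Subvarieties are closed and irreducible, and cycles have real coefficients. Cycles are taken on coarse moduli spaces and compared modulo numerical equivalence, while vector bundles live on the stacks. We write $\Eff_k$ for the closed cone spanned by $k$-dimensional subvarieties. The degree with respect to an ample class is positive on $\Eff_k\setminus\{0\}$, so sets of bounded degree in $\Eff_k$ are bounded \cite{FuLe}. A nef divisor times a pseudoeffective class is pseudoeffective.

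Every map $\oM_{g,n}\to\oM_g$ forgetting all markings is denoted $\pi$. The map $f_i:\oM_{g,n}\to\oM_{g,1}$ remembers only the $i$-th marking. The cotangent class $\psi$ on $\oM_{g,1}$ is nef \cite[Ch.~XIV]{ACG}, and hence so is $\omega_i=f_i^*\psi$. The complement of the boundary divisor $\Delta_0$ is the locus $\calM_{g,n}^{ct}$ of curves of compact type. We write $\delta_{12}$ for the class of the image of $\sigma$, so that $\sigma^*\delta_{12}=-\psi$.

\subsection{The Hodge bundle}
The Hodge bundle $\EE$ is nef. By \cite{FL}, \cite{DPS}, the product of a Schur polynomial of $\EE$ with nef divisors is therefore non-negative on pseudoeffective classes. A product of Schur polynomials is a non-negative combination of Schur polynomials. Moreover, in $\lambda_1^k$ every Schur polynomial of degree $k$ occurs with coefficient at least one. Two consequences are that
\begin{equation}\label{eq:schur}
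0\le\lambda_g\lambda_{g-1}\cdot\alpha\le\lambda_g\lambda_1^{g-1}\cdot\alpha\qquad(\alpha\in\Eff_{2g-1}),
\end{equation}
and that
\begin{equation}\label{eq:schur2}
\lambda_1^k\cdot\alpha=0\ \Longrightarrow\ \ch_k(\EE)\cdot\alpha=0\qquad(\alpha\in\Eff_k).
\end{equation}

Mumford \cite{Mum} proved that $c(\EE)c(\EE^\vee)=1$. The class $\lambda_g\lambda_{g-1}$ is a non-zero multiple of $\ch_{2g-1}(\EE)$ and vanishes on the boundary of $\oM_g$ \cite{Fab99}. The divisor $12\lambda_1-\delta_0$ is nef on $\oM_g$ \cite{Fab96}.

The class $\lambda_g$ vanishes on $\Delta_0$. Suppose that a divisor class $D$ is $\QQ$-linearly equivalent to an effective divisor on $Z\setminus\Delta_0$, where $Z$ is a subvariety. Then $D\cdot Z$ is an effective cycle plus a cycle in $\Delta_0$, and so
\begin{equation}\label{eq:ct}
\lambda_g D\,D_1\cdots D_j\cdot Z\ge0
\end{equation}
for all nef divisors $D_1,\dots,D_j$, where $j=\dim Z-g-1$.

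\subsection{Hyperelliptic curves of compact type}
The rational Picard group of the locus $\calH_g$ of smooth hyperelliptic curves is zero. On $\calH_g^{ct}=\oH_g\setminus\Delta_0$ the relation of Cornalba and Harris \cite{CH} reads
\begin{equation}\label{eq:CH}
(2g+1)\lambda_1=\sum_{i=1}^{\lfloor g/2\rfloor}i(g-i)\delta_i.
\end{equation}
Thus $M$ is trivial on $\calH_g^{ct}$, and $\lambda_gM\cdot\oH_g=0$.

\subsection{The Ceresa normal function}
Let $g\ge3$, and let $\nu$ be the normal function of the Ceresa cycle $C-C^-$, with values in the primitive intermediate Jacobian. Locally $\nu$ is a map to a fixed real torus. Let
$$
N_C\subset H^1(C,T_C)
$$
be the kernel of its derivative at a smooth curve $C$. This is a complex subspace; see \cite[Sec.~3]{Hai24}.

\begin{thm}[{Hain--Reed \cite[Thm.~3]{HR}, Hain \cite[Sec.~13, 14]{Hai13}}]\label{thm:HR}
The class $M$ is the first Chern class of a line bundle on $\oM_g$ with a smooth semipositive metric over $\calM_g^{ct}$. The metric extends continuously along arcs transverse to $\Delta_0$. At a smooth curve $C$, the kernel of its curvature is $N_C$.
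\end{thm}

For the last sentence, recall that the curvature is a positive multiple of the polarization applied to the derivative of $\nu$. By Griffiths transversality this derivative has Hodge types $(-1,0)$ and $(0,-1)$, where the associated Hermitian form is definite.

The maximum principle on transverse discs shows that the local weights of the metric are bounded above near a smooth point of $\Delta_0$. They therefore extend plurisubharmonically over those points, and then over the remaining set of codimension two. So $M$ has a singular semipositive metric on all of $\oM_g$. It follows that $M$ is pseudoeffective on any smooth projective variety mapping to $\oM_g$ with image not contained in $\Delta_0$. As $\lambda_g$ vanishes on $\Delta_0$, we get
\begin{equation}\label{eq:Mnef}
\lambda_gMA^{k-g-1}\cdot Z\ge0
\end{equation}
for $A$ ample and {\em every} subvariety $Z\subset\oM_g$ of dimension $k\ge g+1$.

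A class $\xi\in H^1(C,T_C)$ is {\em supported} on an effective divisor $B$ if it maps to zero in $H^1(C,T_C(B))$.

\begin{thm}[Collino--Pirola \cite{CP}]\label{thm:CP}
Let $\xi\in N_C$, and let $\alpha,\alpha'\in H^0(C,K_C)$ be linearly independent, with $\xi\alpha=\xi\alpha'=0$ in $H^1(C,\mathcal O_C)$. Then $\xi$ is supported on the base divisor of the pencil $\langle\alpha,\alpha'\rangle$.
\end{thm}

What is proved in \cite{CP} is that the conclusion holds when the infinitesimal invariant of $\nu$ vanishes on $\xi\otimes(\alpha\wedge\alpha'\wedge\bar\tau)$ for all holomorphic forms $\tau$ orthogonal to $\alpha$ and $\alpha'$; see also \cite{Den}. These values are pairings with the derivative of $\nu$ along $\xi$, so they vanish for $\xi\in N_C$.

\section{Negative subvarieties}\label{sec:negative}
We restate negativity in terms of limits of cycles. In this form it can be pulled back along morphisms.

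\begin{lem}\label{lem:neg}
For a subvariety $X$ the following are equivalent.
\begin{enumerate}
\item[(a)] $X$ is negative.
\item[(b)] $[X]$ is not a limit of effective cycles that do not have $X$ as a component.
\item[(c)] If effective cycles $a_jX+R_j$ converge to $t[X]$, and $X$ is not a component of any $R_j$, then $a_j\to t$ and $[R_j]\to0$.
\end{enumerate}
They imply statements (1) and (2) of Theorem \ref{thm:main} for $X$.
\end{lem}
\begin{proof}
The equivalence of (a) and (b) is the separation of a point from a closed convex cone, and (c) clearly implies (b). Assume (a). The $a_j$ are bounded, so consider a subsequence along which $a_j\to a$. Then $[R_j]\to(t-a)[X]$. Taking degrees gives $t\ge a$, and applying $\gamma$ gives $t\le a$. This proves (c).

Statement (2) is (c) for a constant sequence. For (1), write $[X]=\alpha+\alpha'$ with $\alpha,\alpha'$ pseudoeffective, approximate both by effective cycles, and apply (c) to the sums. The total degree of the components other than $X$ tends to zero, so $\alpha$ and $\alpha'$ are multiples of $[X]$.
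\end{proof}

\begin{lem}\label{lem:conc}
Let $h$ be a morphism of projective varieties, and let $X$ be a subvariety of the source such that $h(X)$ is negative. Set $e=\dim X-\dim h(X)$. Let $Z_j$ be effective cycles converging to $[X]$, and let $Z_j''$ be the part of $Z_j$ formed by the components $Z$ with $h(Z)\ne h(X)$. Then
$$
h_*(D_1\cdots D_e\cdot Z_j'')\longrightarrow 0
$$
for all divisor classes $D_1,\dots,D_e$.
\end{lem}
\begin{proof}
Products of $e$ divisors are linear combinations of $e$-th powers of very ample classes. So we may take all $D_i$ equal to one very ample class $A$.

Let $Z$ be a component of $Z_j$. If $h(Z)=h(X)$, then $h_*(A^e\cdot Z)$ is a non-negative multiple of $h(X)$. If $h(Z)\subsetneq h(X)$, it is zero. Otherwise $Z\cap h^{-1}(h(X))$ has smaller dimension than $Z$. The intersection of $Z$ with $e$ general members of $|A|$ then has no component inside $h^{-1}(h(X))$.

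Hence $h_*(A^e\cdot Z_j'')$ is represented by an effective cycle that does not have $h(X)$ as a component. Since $h_*(A^e\cdot Z_j)$ converges to a multiple of $[h(X)]$, we conclude by Lemma \ref{lem:neg}(c).
\end{proof}

\section{Intersection numbers on the hyperelliptic locus}\label{sec:numbers}
Set $b=2g+2$. A stable $b$-pointed rational curve $P$ has an admissible double cover $C\to P$ branched at the markings. Marking the first $n$ ramification points and stabilizing defines a map
$$
\rho_n:\oM_{0,b}\to\oM_{g,n},
$$
which is generically finite onto $\oH_{g,n,0,0}$.

Call a boundary divisor $D_S=D_{S^c}$ of $\oM_{0,b}$, and the corresponding node, even or odd according to the parity of $|S|$. Over an even node lie two non-separating nodes with the same smoothing parameter. Over an odd node lies one separating node, whose smoothing parameter is a square root of the one below.

A rational component of $C$ that contains a marked ramification point lies over a component of $P$ with exactly two branch points, counting odd nodes. That component of $P$ must also have an even node. So the component of $C$ is neither contracted by stabilization nor turned into a rational tail. We obtain
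\begin{equation}\label{eq:rho}
\rho_0^*\delta_0=2\sum_{\rm even}D_S,\qquad \rho_n^*\omega_i=\tfrac12\psi_i,\qquad\rho_2^*\delta_{12}=0.
\end{equation}

For odd $k$, let $\tau_{S,k}$ be the pushforward from $D_S$ of
$$
\sum_{i+j=k-1}(-1)^i\psi_\bullet^i\psi_\star^j,
$$
where $\psi_\bullet$ and $\psi_\star$ are the cotangent classes at the two branches of the node. We use the Arbarello--Cornalba classes $\kappa_k$, and write $B_k$ for the Bernoulli numbers.

\begin{lem}\label{lem:ch}
For odd $k$ we have
$$
\rho_0^*\ch_k(\EE)=\frac{B_{k+1}}{(k+1)!}\,(2-2^{-k})\Big(\kappa_k+\sum_{\rm even}\tau_{S,k}\Big).
$$
In particular $\rho_0^*(16\lambda_1-\delta_0)=2\kappa_1$.
\end{lem}
\begin{proof}
Apply Mumford's formula for $\ch_k(\EE)$ (see \cite{Mum}, \cite[Ch.~XVII]{ACG}) to $C$ with all $b$ ramification points marked. The log canonical bundle of $C$ is pulled back from $P$, and cotangent classes are halved at the ramification points. So $\rho_0^*\ch_k(\EE)$ is $B_{k+1}/(k+1)!$ times
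$$
2\kappa_k-2^{-k}\sum_i\psi_i^k+2\sum_{\rm even}\tau_{S,k}+2^{-k}\sum_{\rm odd}\tau_{S,k}.
$$
The same formula for $P$ gives $\kappa_k-\sum\psi_i^k+\sum\tau_{S,k}=0$, the last sum being over all boundary divisors. Subtracting $2^{-k}$ times this relation proves the first claim. For $k=1$ it reads $8\rho_0^*\lambda_1=\kappa_1+\sum_{\rm even}D_S$, and \eqref{eq:rho} gives the second.
\end{proof}

The first part of the next statement is known \cite{FP}. The second is the obstruction behind Theorem \ref{thm:two}.

\begin{prop}\label{prop:numbers}
For $g\ge2$:
\begin{enumerate}
\item $\lambda_g\lambda_{g-1}\cdot\oH_g>0$;
\item the class $\zeta=\rho_{0*}(\psi_1\psi_2-2\psi_1^2)$ on $\oM_g$ is not pseudoeffective.
\end{enumerate}
\end{prop}
\begin{proof}
Recall that on $\oM_{0,n}$ a monomial $\prod\psi_i^{a_i}$ of top degree has integral $(n-3)!/\prod a_i!$.

(1) For $k=2g-1=b-3$, the class $\kappa_k$ and each even $\tau_{S,k}$ have degree $1$. Hence $\ch_{2g-1}(\EE)\cdot\oH_g\ne0$, and the claim follows from \eqref{eq:schur}.

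(2) The class $\zeta$ has dimension $k=2g-3=b-5$. By symmetry $\zeta=\rho_{0*}q$, where
$$
q=\psi_1\psi_2-\psi_1^2-\psi_2^2.
$$
Since $1-\frac12-\frac12=0$, the product of $q$ with any monomial in the other $\psi$ classes has integral zero, on every $\oM_{0,n}$. An integral of $q$ against a monomial in $\kappa$ classes is a linear combination of such integrals on spaces with more markings. So it also vanishes. In particular, by Lemma \ref{lem:ch},
\begin{equation}\label{eq:zero}
(16\lambda_1-\delta_0)^k\cdot\zeta=0.
\end{equation}

Next we compute $q\cdot\tau_{S,k}$ for even $S$. It is zero if the markings $1$ and $2$ lie on the same side of the node, for the reason just given. There are $2^{b-3}$ even sets $S$ with $1\in S$ and $2\notin S$. For such a set the two factors of $D_S$ have even dimensions $u$ and $v$, with $u+v=k+1$. The monomials $\psi_1\psi_2$, $\psi_1^2$ and $\psi_2^2$ pair with $\tau_{S,k}$ to give $-uv$, $\binom u2$ and $\binom v2$. Thus
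$$
q\cdot\Big(\kappa_k+\sum_{\rm even}\tau_{S,k}\Big)=-2^{b-3}\binom{k+1}2\ne0,
$$
and so $\ch_k(\EE)\cdot\zeta\ne0$.

Suppose that $\zeta$ is pseudoeffective. The class $16\lambda_1-\delta_0$ is the sum of the nef classes $4\lambda_1$ and $12\lambda_1-\delta_0$. Expanding \eqref{eq:zero} therefore gives $\lambda_1^k\cdot\zeta=0$. By \eqref{eq:schur2} we get $\ch_k(\EE)\cdot\zeta=0$, a contradiction.
\end{proof}

\section{A uniform inequality from the Ceresa cycle}\label{sec:ceresa}
For a holomorphic differential $\alpha$ on a smooth curve $C$, set
$$
K_\alpha=\{\xi\in H^1(C,T_C):\xi\alpha=0\}.
$$

\begin{prop}\label{prop:point}
If $C$ is not hyperelliptic, then $\dim(N_C\cap K_\alpha)\le1$ for general $\alpha$.
\end{prop}
\begin{proof}
Let $\alpha$ have simple zeros, forming a set $D$ of $2g-2$ points. The sequence
$$
0\to T_C\xrightarrow{\ \alpha\ }\mathcal O_C\to\mathcal O_D\to0
$$
identifies $K_\alpha$ with the space of functions on $D$ modulo constants. For $B\subset D$, the classes supported on $B$ form the subspace $K_B$ represented by the functions that vanish outside $B$.

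We use the general position theorem for the canonical curve \cite[Ch.~III]{ACGH}. There is a dense Zariski open set $U\subset\PP H^0(K_C)$ over which the zeros are simple, any $g-1$ of them impose independent conditions on $H^0(K_C)$, and their monodromy is the full symmetric group. A pencil containing $\alpha\in U$ thus has at most $g-2$ base points. Shrink $U$ so that $N_\alpha=N_C\cap K_\alpha$ has constant dimension $d$, and suppose that $d\ge2$.

Each $\xi\in N_\alpha$ defines a symmetric bilinear form on $H^0(K_C)/\CC\alpha$. The determinant of this form vanishes on a subset of $N_\alpha$ of dimension at least $d-1$. Every $\xi$ in this subset kills a pencil containing $\alpha$. By Theorem \ref{thm:CP}, it lies in one of the finitely many spaces $K_B$ with $|B|=g-2$. Hence for every $\alpha\in U$ there is such a $B$ with
\begin{equation}\label{eq:hyp}
\dim(N_\alpha\cap K_B)\ge d-1.
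\end{equation}
The pairs $(\alpha,B)$ form an irreducible finite cover of $U$, on which \eqref{eq:hyp} is a closed condition. So \eqref{eq:hyp} holds for {\em all} $B$ with $|B|=g-2$.

Take any two points $x,y\in D$, and split the others into sets $B$ and $B'$ of size $g-2$. Then $K_B\cap K_{B'}=0$. By \eqref{eq:hyp}, the intersection of $N_\alpha$ with $K_B\oplus K_{B'}$ has dimension at least $2d-2\ge d$, so it is all of $N_\alpha$. Every element of $N_\alpha$ therefore takes equal values at $x$ and $y$. As $x$ and $y$ were arbitrary, $N_\alpha=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gap}]
Let $Y\subset\oM_g$ be a subvariety of dimension $s\ge2g-1$ containing a smooth non-hyperelliptic curve. We will find a proper closed subset $Y'\subset Y$ and a constant $c_Y>0$ such that \eqref{eq:gap} holds with this constant for all $Z\subset Y$ not contained in $Y'$. The theorem then follows by Noetherian induction, starting from $Y=\oM_g$.

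Choose a smooth projective variety $\widetilde Y$ that carries a family of stable curves and maps generically finitely onto $Y$. Let $p:\PP\to\widetilde Y$ be the bundle of rank one quotients of $\EE$. The class $\eta=c_1(\mathcal O_\PP(1))$ is nef, and Mumford's relation gives
\begin{equation}\label{eq:segre}
p_*\eta^{2g-1}=\lambda_g,\qquad p_*\eta^{2g}=0.
\end{equation}

Pick a point $y\in\widetilde Y$ whose curve $C$ is smooth and non-hyperelliptic, and at which $T_y\widetilde Y\to H^1(C,T_C)$ is injective. Pick $\alpha$ as in Proposition \ref{prop:point}, so that
$$
\Lambda=T_y\widetilde Y\cap N_C\cap K_\alpha
$$
has dimension at most one. Choose rational functions $h_1,\dots,h_s$ that are local coordinates at $y$, with each $dh_i$ injective on $\Lambda$. After blowing up $\widetilde Y$ away from $y$, they are morphisms to $\PP^1$. The classes $F_i=h_i^*\mathcal O(1)$ are nef and satisfy $F_i^2=0$, and their sum is big.

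We claim that each class $\eta+M+F_i$ is big on $\PP$. Give its three terms the Hodge metric, the metric of Theorem \ref{thm:HR}, and the Fubini--Study metric. All three are singular semipositive metrics, smooth over the locus of smooth curves. For the Hodge metric this holds across the boundary too, because the norm of a nowhere zero local section of $\EE$ is locally bounded below.

Consider the point of $\PP$ over $y$ given by orthogonal projection onto $\CC\alpha$. By Griffiths' curvature formula \cite{Gri}, the curvature of $\eta$ at this point is the direct sum of a positive form on the vertical tangent space and a positive multiple of $\xi\mapsto\|\xi\alpha\|^2$ on the horizontal one. So the kernel of the curvature of $\eta+M$ is the horizontal lift of $\Lambda$. The curvature of $\eta+M+F_i$ is then strictly positive near this point. By Boucksom \cite[Thm.~1.2]{Bou}, the volume of a line bundle with a singular semipositive metric is at least the integral of the top power of the absolutely continuous part of its curvature. This proves the claim.

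The class $A$ is also big on $\widetilde Y$. Hence for a small rational $\eps>0$ we can fix effective $\QQ$-divisors representing
$$
\eta+M+F_i-\eps A\ \text{ on }\PP,\qquad A-\eps F_i\ \text{ and }\ \sum_iF_i-\eps A\ \text{ on }\widetilde Y.
$$
Take the union of the supports of the divisors on $\widetilde Y$, together with the points whose entire fiber lies in one of the divisors on $\PP$. Let $Y'$ be its image in $Y$. This is a proper closed subset.

Let $Z\subset Y$ have dimension $2g-1$ and not lie in $Y'$. Choose $\widetilde Z\subset\widetilde Y$ mapping generically finitely onto $Z$. Each of our divisors meets $\widetilde Z$ or $p^{-1}(\widetilde Z)$ properly. In particular
$$
\eta^{2g-1}F_iA^{g-3}(\eta+M+F_i-\eps A)\cdot p^{-1}(\widetilde Z)\ge0.
$$
By \eqref{eq:segre} and $F_i^2=0$, this says that
$$
\lambda_gMF_iA^{g-3}\cdot\widetilde Z\ \ge\ \eps\,\lambda_gF_iA^{g-2}\cdot\widetilde Z.
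$$
Applying \eqref{eq:Mnef} to the effective cycle $(A-\eps F_i)\cdot\widetilde Z$ gives
$$
\lambda_gMA^{g-2}\cdot\widetilde Z\ \ge\ \eps\,\lambda_gMF_iA^{g-3}\cdot\widetilde Z.
$$
We combine these inequalities and sum over $i$. Since $(\sum F_i-\eps A)\cdot\widetilde Z$ is effective, we obtain
$$
s\,\lambda_gMA^{g-2}\cdot\widetilde Z\ \ge\ \eps^3\lambda_gA^{g-1}\cdot\widetilde Z.
$$
Dividing by the degree of $\widetilde Z\to Z$ gives \eqref{eq:gap} with $c_Y=\eps^3/s$.
\end{proof}

\begin{prop}\label{prop:H}
For $g\ge2$ the subvariety $\oH_g\subset\oM_g$ is negative.
\end{prop}
\begin{proof}
For $g=2$ there is no other subvariety of the same dimension. For $g\ge3$, choose $A$ with $A-\lambda_1$ ample, and set
$$
\gamma=\lambda_gMA^{g-2}-c\,\lambda_g\lambda_{g-1}.
$$
Then $\gamma\cdot\oH_g<0$ by \eqref{eq:CH} and Proposition \ref{prop:numbers}(1). On a subvariety of the boundary the second term vanishes, and the first is non-negative by \eqref{eq:Mnef}. Any remaining $Z$ of dimension $2g-1$ contains a smooth non-hyperelliptic curve. For it, $\gamma\cdot Z\ge0$ by Theorem \ref{thm:gap} and \eqref{eq:schur}.
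\end{proof}

\section{One Weierstrass point, or one conjugate pair}\label{sec:one}
Let $T$ be the symmetric theta class on the universal Jacobian over $\calM_g^{ct}$, normalized to be trivial on the zero section. It is relatively ample, and multiplication by $N$ pulls it back to $N^2T$. The map
$$
s:(C,x)\mapsto (2g-2)x-K_C
$$
to the universal Jacobian extends to $\calM_{g,1}^{ct}$; see \cite{Hai13}. Let $\theta$ be any extension of $s^*T$ to $\oM_{g,1}$. Since $s$ vanishes on $W$, the class $\theta$ is trivial on $W\setminus\Delta_0$.

For a sufficiently ample class $A$ on $\oM_g$, the class $T+A$ is ample on the universal Jacobian. Its pullback under $Ns$ is $N^2\theta+A$, which is therefore semiample on $\calM_{g,1}^{ct}$. Applying \eqref{eq:ct} and letting $N\to\infty$, we get
\begin{equation}\label{eq:theta}
\lambda_g\theta\lambda_1^{g-2}\cdot Z\ge0
\end{equation}
for every subvariety $Z\subset\oM_{g,1}$ of dimension $2g-1$. Equality holds for $Z=W$.

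\begin{lem}\label{lem:theta}
There is an $\eps>0$ such that
$$
\lambda_g\theta\lambda_1^{g-2}\cdot Z\ge\eps\,\lambda_g\lambda_1^{g-1}\cdot Z
$$
for every $Z\subset\oM_{g,1}$ of dimension $2g-1$ with $\pi(Z)=\oH_g$ and $Z\ne W$.
\end{lem}
\begin{proof}
Let $\calC\to\calH_g^{ct}$ be the universal curve. An admissible double cover of compact type has only odd nodes, and all its components have positive genus, so it is stable. Hence $\calC$ is a smooth stack. Moreover $W\cap\calC$ is \'etale over $\calH_g^{ct}$ and avoids the nodes, so its normal bundle has class $-\psi$. The boundary divisors of $\calC$ are $E_1,\dots,E_{g-1}$, where on $E_i$ the unmarked side of the node has genus $i$.

On a smooth fiber, $\theta$ is a positive rational multiple of the canonical class, and so is the divisor of Weierstrass points. Since $\Pic_\QQ(\calH_g)=0$, we can write
$$
\theta=aW+\sum_{i=1}^{g-1}v_iE_i\quad\text{in }\Pic_\QQ(\calC),\qquad a>0.
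$$
Restricting to $W$, where $\theta$ is trivial, gives $a\psi=\sum v_iE_i$ there.

On $\oM_{0,b}$, let $D_t$ be the sum of the $D_S$ with $|S|=t$ and $1\notin S$, for $2\le t\le b-2$. Pull the last relation back by $\rho_1$ and average over the permutations fixing the first marking. We find that $a\psi_1-\sum v_iD_{2i+1}$ is a combination of the $D_t$ with $t$ even. On the other hand, averaging the usual boundary expression for $\psi_1$ gives
$$
\psi_1=\sum_{t=2}^{b-2}\frac{t(t-1)}{(b-1)(b-2)}D_t.
$$

The classes $D_t$ are linearly independent. Indeed, a relation would give a non-constant unit on $\calM_{0,b}$ that is symmetric up to scalars. With the first point at infinity, every unit is a constant times a monomial of total degree zero in the differences of the other points. Symmetry makes all exponents equal, and hence zero.

Comparing coefficients shows that every $v_i$ is positive. By \eqref{eq:CH}, for small $\eps>0$ the class $\theta-\eps\lambda_1$ is represented on $\calC$ by an effective divisor supported on $W\cup\bigcup E_i$. This divisor does not contain $Z\cap\calC$, so \eqref{eq:ct} applies.
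\end{proof}

\begin{prop}\label{prop:W}
The subvarieties $W\subset\oM_{g,1}$ and $\oH_{g,0,2,0}\subset\oM_{g,2}$ are negative.
\end{prop}
\begin{proof}
Let $X$ be either of them. Suppose that effective cycles $Z_j$, not having $X$ as a component, converge to $[X]$. Let $Z_j'$ be the part of $Z_j$ formed by the components that map onto $\oH_g$. By Proposition \ref{prop:H}, we may apply Lemma \ref{lem:conc} to $\pi$.

For $X=W$ it gives $\pi_*Z_j'\to\pi_*W$. By \eqref{eq:theta} and Lemma \ref{lem:theta},
$$
0=\lim\lambda_g\theta\lambda_1^{g-2}\cdot Z_j\ \ge\ \eps\lim\lambda_g\lambda_1^{g-1}\cdot Z_j'=\eps\,\lambda_g\lambda_1^{g-1}\cdot W.
$$
The last number is positive by \eqref{eq:schur} and Proposition \ref{prop:numbers}(1), a contradiction.

For $X=\oH_{g,0,2,0}$, consider
$$
G=\frac{\omega_1+\omega_2}{g-1}-\delta_{12}.
$$
If $C$ is smooth and hyperelliptic, then $G$ is numerically equivalent on $C\times C$ to the graph of the involution. This graph is an irreducible curve of self-intersection $2-2g<0$, and it is the fiber of $X$. Hence $\pi_*(G\cdot X)$ is a negative multiple of $[\oH_g]$, while each $\pi_*(G\cdot Z_j')$ is a non-negative multiple. By Lemma \ref{lem:conc} the latter classes converge to the former, again a contradiction.
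\end{proof}

\section{Two Weierstrass points, and the general case}\label{sec:two}
We first record a positivity property of the classes contracted by a forgetful map.

\begin{lem}\label{lem:contracted}
If $\beta$ is a pseudoeffective class on $\oM_{g,2}$ and $f_{1*}\beta=0$, then $\pi_*\big(\omega_1(\omega_2-\delta_{12})\beta\big)$ is pseudoeffective.
\end{lem}
\begin{proof}
Let $\Sigma\subset\oM_{g,1}$ be the closed locus where the marking lies on a smooth rational component with exactly two nodes. The class $\psi$ is numerically trivial on $\Sigma$. Over a point $(C,x)\notin\Sigma$, the fiber of $f_1$ is the stable curve $C$. The class $\omega_2-\delta_{12}$ restricts to it as $K_C-x$, which has non-negative degree on every component.

Let $A$ be ample on $\oM_{g,2}$, and let $\eps>0$ be rational. Then $\omega_2-\delta_{12}+\eps A$ is relatively ample over the complement of $\Sigma$. So for a sufficiently ample class $A'$ on $\oM_{g,1}$, a multiple of
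$$
L=\omega_2-\delta_{12}+\eps A+f_1^*A'
$$
has its base locus inside $f_1^{-1}(\Sigma)$.

If a subvariety $Z$ lies in $f_1^{-1}(\Sigma)$, then $\omega_1\cdot Z=0$. If it does not, then $L\cdot Z$ is effective. In both cases $\omega_1L\cdot Z$ is pseudoeffective. By continuity $\omega_1L\beta$ is pseudoeffective, and so is its image under $\pi_*$. The term $f_1^*A'$ does not contribute to this image, because $f_{1*}\beta=0$. Now let $\eps\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:two}]
The map $f_1$ has degree $2g+1$ on $\oH_{g,2,0,0}$ and degree one on $\sigma(W)$. The class in the theorem is therefore a positive multiple of
$$
\beta=\rho_{2*}[\oM_{0,b}]-\sigma_*\rho_{1*}[\oM_{0,b}],
$$
and $f_{1*}\beta=0$. By \eqref{eq:rho}, the class $\omega_1(\omega_2-\delta_{12})$ pulls back to $\frac14\psi_1\psi_2$ under $\rho_2$. It pulls back to $2\psi^2$ under $\sigma$, and so to $\frac12\psi_1^2$ under $\sigma\rho_1$. Hence
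$$
\pi_*\big(\omega_1(\omega_2-\delta_{12})\beta\big)=\tfrac14\rho_{0*}(\psi_1\psi_2-2\psi_1^2)=\tfrac14\zeta.
$$
This class is not pseudoeffective, by Proposition \ref{prop:numbers}(2). By Lemma \ref{lem:contracted}, neither is $\beta$.
\end{proof}

\begin{prop}\label{prop:WW}
The subvariety $X=\oH_{g,2,0,0}\subset\oM_{g,2}$ is negative.
\end{prop}
\begin{proof}
Suppose that effective cycles $a_j\sigma(W)+R_j$ converge to $[X]$, where neither $X$ nor $\sigma(W)$ is a component of $R_j$. Looking over a general hyperelliptic curve, we see that $X$ and $\sigma(W)$ are the only subvarieties mapped onto $W$ by both $f_1$ and $f_2$. So we can write $R_j=R_j^1+R_j^2$, where the components of $R_j^1$ have $f_1(Z)\ne W$, and those of $R_j^2$ have $f_1(Z)=W$ and $f_2(Z)\ne W$.

By Proposition \ref{prop:W} and Lemma \ref{lem:conc}, we have $f_{1*}R_j^1\to0$ and $f_{2*}R_j^2\to0$. The latter gives $\pi_*R_j^2\to0$. Since $f_{1*}R_j^2$ is a multiple of $W$ and $\pi_*W\ne0$, we also get $f_{1*}R_j^2\to0$.

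Thus $f_{1*}R_j\to0$, and so $a_j\to2g+1$. The effective cycles $R_j$ then converge to $[X]-(2g+1)[\sigma(W)]$, contradicting Theorem \ref{thm:two}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $X=\oH_{g,\ell,2m,r}$, and let $Z_j$ be effective cycles converging to $[X]$. By Lemma \ref{lem:neg}, it is enough to show that $X$ is a component of some $Z_j$.

Let $I$ consist of the $r$ free markings and one marking from each conjugate pair. Fix an ample class $A$ on $\oM_g$, and for a cycle $Z$ of dimension $2g-1+m+r$ set
$$
\mu(Z)=\pi^*A^{2g-1}\prod_{i\in I}\omega_i\cdot Z.
$$
Then $\mu$ is non-negative on effective cycles, and $\mu(X)>0$.

Consider the finitely many forgetful maps $h$ that remember no marking, one Weierstrass marking, two Weierstrass markings, or one conjugate pair. For each of them $h(X)$ is negative, by Propositions \ref{prop:H}, \ref{prop:W} and \ref{prop:WW}. The number $e=\dim X-\dim h(X)$ equals $|I|$ in the first three cases. In the last case it equals $|I|-1$, and one of the $\omega_i$ with $i\in I$ is pulled back by $h$. So in every case $\mu$ is the product of $e$ divisors with a class pulled back by $h$. By Lemma \ref{lem:conc}, the contribution to $\mu(Z_j)$ of the components with $h(Z)\ne h(X)$ tends to zero.

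Since $\mu(Z_j)\to\mu(X)>0$, for large $j$ some component $Z$ of $Z_j$ has $\mu(Z)>0$ and $h(Z)=h(X)$ for all these $h$. A general point of $Z$ lies over a general hyperelliptic curve $C$. Its first $\ell$ markings map to distinct Weierstrass points of $C$, and each of the $m$ pairs maps to a conjugate pair. The condition $\mu(Z)>0$ says that the markings in $I$ map to a general point of $C^I$.

All $n$ markings therefore have distinct images in $C$. So the general point of $Z$ is a smooth pointed curve belonging to $X$. As $Z$ and $X$ have the same dimension, $Z=X$.
\end{proof}

\end{document}
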